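\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ev}{ev}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\sharpP}{\#\mathsf{P}}
\newcommand{\QMA}{\mathsf{QMA}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
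\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Generic quantum satisfiability is PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Place a qubit at each vertex of a hypergraph and a rank one projector on each edge.
The generic rank of the hypergraph is the dimension of the common kernel for almost every choice of the projectors, and the hypergraph is generically satisfiable when this number is positive.
For graphs there is a simple formula for the generic rank.
Bravyi, Moore and Russell asked how hard it is to compute in general, and Laumann, L\"auchli, Moessner, Scardicchio and Sondhi asked whether generic satisfiability is described by an easily checked property of the hypergraph.
We show that for every $k \geq 3$ it is $\PSPACE$-complete to decide whether a $k$-uniform hypergraph is generically satisfiable, even if its degrees are bounded and no edge is repeated.
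Unless $\NP = \PSPACE$, neither this property nor its negation has short certificates.
The proof makes generic projectors detect the top homology of a complex of independent transversals.
A cycle gives a satisfying state in which poles cancel, and a satisfying state gives back a cycle through its residues.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Generic satisfiability}
Let $H$ be a hypergraph with vertex set $Q$, and put $V = \C^2$.
An instance of \emph{quantum satisfiability} on $H$ assigns to each edge $e$ a rank one projector $\Pi_e$ on $V^{\otimes e}$, extended by the identity to $V^{\otimes Q}$.
It is satisfiable if some nonzero state is killed by all the $\Pi_e$, that is, if the Hamiltonian $\sum_e \Pi_e$ is frustration-free.
When does the hypergraph alone force this to happen?
The relevant invariant is the \emph{generic rank}
\[
  \RR(H) = \min_{(\Pi_e)} \ \dim \bigcap_{e} \ker \Pi_e .
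\]
By the geometrization theorem of Laumann, Moessner, Scardicchio and Sondhi \cite{LMSS10}, almost every choice of projectors attains the minimum.
We call $H$ \emph{generically satisfiable} if $\RR(H) > 0$.
In that case every instance on $H$ is satisfiable, and otherwise almost none is.
This is the property whose threshold is studied in random quantum $k$-SAT, and the one that quantum local lemmas are designed to guarantee.

For graphs everything is known.
A simple graph is generically satisfiable exactly when each component contains at most one cycle, and there is a closed formula for its generic rank \cite{LMSS10}, \cite[Theorem 1]{BMR10}.
For larger edges there are sufficient conditions.
One is that the edges have a system of distinct representatives, in which case there is even a satisfying product state \cite{LLMSS10}.
Others are the quantum Lov\'asz local lemma \cite{AKS12} and its refinement by Shearer's criterion \cite{SMLM16}.
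None of them is necessary.

\subsection{The complexity of the generic rank}
Two questions about $\RR(H)$ date from the first papers on the subject.
Laumann, L\"auchli, Moessner, Scardicchio and Sondhi \cite[closing section]{LLMSS10} asked whether generic satisfiability is encoded by an easily checked property of $H$, and whether a straightforward function computes $\RR(H)$.
Bravyi, Moore and Russell \cite[Section 7]{BMR10} asked for the computational complexity of $\RR(H)$.
They expected it to be at least $\sharpP$-hard, and noted that they knew neither a proof of $\NP$-hardness nor one of membership in $\sharpP$.
Our main result answers these questions.
A hypergraph is \emph{simple} if it has no repeated edges.

\begin{theoremx}[Theorem \ref{thm:main}]\label{thm:A}
For every $k \geq 3$, deciding whether a $k$-uniform hypergraph is generically satisfiable is $\PSPACE$-complete.
It remains so for simple hypergraphs of maximum degree at most $2^k + 1$.
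\end{theoremx}

So the problem jumps from polynomial time to polynomial space between $k = 2$ and $k = 3$.
The generic rank can be computed in polynomial space, and approximating it within any factor is $\PSPACE$-hard, hence also $\sharpP$-hard.
Unless $\NP = \PSPACE$, the function $\RR$ is not in $\sharpP$, and neither generic satisfiability nor its failure has certificates that can be checked in polynomial time.
In particular, one cannot expect a criterion like Hall's theorem once entangled states are allowed.

\subsection{Earlier hardness results}
When the projectors are part of the input, quantum $k$-SAT with an inverse polynomial promise gap is $\QMA_1$-complete for $k \geq 3$ \cite{Bra06,GN16}.
With an exponentially small gap, problems of this kind become $\PSPACE$-complete \cite{FL18,Li22}, and Rudolph \cite{Rud24} deduced that the homology of clique complexes is $\PSPACE$-complete as well.
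These reductions write a computation into the entries of the projectors.
Perturbing the projectors can destroy the satisfying state, so they do not apply to $\RR(H)$.

For generic projectors, the closest result that we know concerns large local dimension.
He, Li, Sun and Zhang \cite{HLSZ19} proved that Shearer's criterion is necessary and sufficient if only the relative ranks of the projectors are prescribed and the local dimensions are unrestricted.
Testing that criterion is $\sharpP$-hard \cite{HSV18}, and hence so is this variant of the problem.
The bounds on the local dimensions in \cite{HLSZ19} are doubly exponential in the number of edges, and the ranks grow with the dimensions.
Theorem \ref{thm:A} concerns qubits and rank one.

\subsection{Cycles and residues}
The difficulty in a reduction is that a positive instance has to remain satisfiable whatever the projectors are.
We find a homological reason for this to happen.

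A \emph{partitioned graph} is a simple graph $\Gamma$ whose vertex set is divided into cliques $P_1, \dots, P_n$ of size at least two, called \emph{parts}.
A \emph{transversal} is an element of $P_1 \times \dots \times P_n$, and it is \emph{independent} if no two of its entries are adjacent.
A \emph{transversal cycle} is a complex function $x$ on transversals that is supported on the independent ones and satisfies
\begin{equation}\label{eq:cycle}
  \sum_{j_y \in P_y} x(j_1, \dots, j_n) = 0
\end{equation}
for every $y$ and every choice of the other $n-1$ entries.
These functions form the reduced homology of the independence complex of $\Gamma$ in degree $n-1$.

\begin{theoremx}[Theorem \ref{thm:reduction}]\label{thm:B}
Given a partitioned graph $\Gamma$, one can construct in polynomial time a simple hypergraph, with edges of sizes two and three and maximum degree at most four, that is generically satisfiable if and only if $\Gamma$ has a nonzero transversal cycle.
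\end{theoremx}

The proof starts with a gadget that turns a qubit into a \emph{parameter}.
A state satisfying this gadget amounts to a polynomial family of states of the other qubits, with a prescribed bound on its degree.
Each part $P_y$ receives a parameter $r_y$.
For general projectors, each independent transversal $J$ then gives a family $\Psi_J$ that satisfies all the constraints, except that its degree in each $r_y$ is too large by one.
The expression
\[
  \frac{1}{r_1 \cdots r_n} \sum_J x(J)\, \Psi_J
\]
has the right degrees, and its poles cancel when $x$ satisfies \eqref{eq:cycle}.
For the converse we are free to choose the projectors.
We choose them so that a nonzero cycle can be read off from any nonzero satisfying state by an operation resembling an iterated residue.

\subsection{Reader's guide}
Section \ref{sec:rank} rewrites the problem in terms of polynomials, proves the upper bound on its complexity, and shows how to make a hypergraph uniform.
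Section \ref{sec:parameters} constructs the parameters.
In Section \ref{sec:cycles} we prove that the existence of a transversal cycle is $\PSPACE$-hard.
That section is combinatorial and can be read on its own.
The two directions of Theorem \ref{thm:B} occupy Sections \ref{sec:complete} and \ref{sec:sound}, and Section \ref{sec:main} assembles the proofs and lists two questions.

\section{The generic rank of a hypergraph}\label{sec:rank}

We say that a property holds for \emph{general} data if it holds on a nonempty Zariski open set.

\subsection{Clauses as polynomials}
We use the name $q$ of a vertex as an indeterminate, and identify the dual of its copy of $V$ with $\langle 1, q\rangle$.
The vector $(\omega_0, \omega_1)$ takes the value $\omega_0$ at $1$ and $\omega_1$ at $q$.
A state $\psi \in V^{\otimes Q}$ is then a linear functional on \emph{multiaffine} polynomials, those of degree at most one in each indeterminate.

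A \emph{clause} on an edge $e$ is a multiaffine polynomial $f$ in the vertices of $e$.
The state $\psi$ \emph{satisfies} $f$ if $\psi(fh) = 0$ for all multiaffine $h$ in the vertices outside $e$.
For $f \neq 0$ these states form the kernel of a rank one projector on $e$, and every such projector arises in this way.
We also allow $f = 0$, which does not affect $\RR(H)$.
The first assertion below is the geometrization theorem of \cite{LMSS10}.

\begin{lemma}\label{lem:generic}
For general clauses the satisfying states form a space of dimension $\RR(H)$.
In particular, $H$ is generically satisfiable as soon as it is satisfiable for a Zariski dense set of choices of clauses.
If the edges have bounded size, then $\RR(H)$ can be computed in polynomial space.
\end{lemma}

\begin{proof}
The satisfying states form the kernel of a matrix with $2^{|Q|}$ columns, each of whose entries is zero or a coefficient of a clause.
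The rank of this matrix is maximal wherever a suitable minor is nonzero, which proves the first two assertions.

That minor has degree at most $2^{|Q|}$, so it is nonzero at some point with all coordinates in $\{0, 1, \dots, 2^{|Q|}\}$.
We run through these points and record the largest rank.
The rank of an integer matrix is computable in uniform $\mathsf{NC}^2$ \cite{IMR80,Mul87}, and therefore in space $O(\log^2 L)$ for a matrix described by $L$ bits \cite{Bor77}.
Here $\log L$ is polynomial in the size of $H$, and an entry can be recomputed whenever it is needed.
\end{proof}

\subsection{Uniform hypergraphs}
Small edges can be enlarged by dummy qubits whose states are forced, as in Sattath \cite{Sat13}.
We need a forcing gadget that works for all choices of clauses.
We use the following result \cite[Theorem 1]{LLMSS10}: if one can choose a vertex in each edge so that the chosen vertices are distinct, then every choice of clauses is satisfied by a nonzero product state.

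\begin{lemma}\label{lem:uniform}
Fix $k \geq 3$.
Let $H$ be a simple hypergraph with edges of size at most $k$ and degrees at most $2^k+1$.
One can construct in polynomial time a simple $k$-uniform hypergraph $H'$ with degrees at most $2^k + 1$ that is generically satisfiable if and only if $H$ is.
\end{lemma}

\begin{proof}
Take a complete binary tree with $2^k$ leaves.
We define a hypergraph $G$ on its inner nodes and one extra vertex $v$.
Represent a leaf by the last node at which the path from the root to it turns left, or by $v$ if there is no such node.
Distinct leaves have distinct representatives.
The edge of a leaf consists of $v$ and all but one of the $k$ inner nodes on its path.
The omitted node must be neither the parent nor the representative of the leaf, and sibling leaves must omit different nodes.
This can be arranged, because a right leaf has at least $k-2 \geq 1$ options and a left leaf has $k - 1 \geq 2$.
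Then $G$ is simple and $k$-uniform, and every choice of clauses on it is satisfied by a nonzero product state.

Read the two basis vectors at an inner node as left and right.
On the edge of a leaf, take the monomial clause forbidding the basis states in which $v$ is $(0,1)$ and all other vertices of the edge point towards that leaf.
In any basis state the directions lead from the root to some leaf.
So for these special clauses, every satisfying state has the vector $(1,0)$ at $v$ as a tensor factor.

To obtain $H'$, add to each edge $e$ of $H$ the vertices $v$ of $k - |e|$ new copies of $G$.
Suppose $H$ is generically satisfiable, and take any clauses on $H'$.
Putting each copy of $G$ in a satisfying product state turns the remaining clauses into clauses on $H$, and these can be satisfied.
Conversely, take unsatisfiable clauses on $H$, regard them as polynomials on the enlarged edges, and use the special clauses on each copy of $G$.
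Every $v$ is then forced to be $(1,0)$, so the instance on $H'$ is unsatisfiable.
\end{proof}

\section{Variables and parameters}\label{sec:parameters}

In this section we replace hypergraphs by a more flexible language, in which an indeterminate can have any degree and can play one of two dual roles.

\subsection{Systems of equations}

\begin{definition}\label{def:pattern}
A \emph{pattern} consists of a finite set of \emph{letters}, each of them either a \emph{variable} or a \emph{parameter}, a degree $d(q) \geq 1$ for every letter $q$, and a family of distinct sets of two or three letters, called \emph{supports}.
Each parameter lies in exactly one support, and each variable $q$ in at most $2d(q)$.
A \emph{system} on the pattern assigns to each support a multiaffine polynomial in its letters, called an \emph{equation}.

Consider linear maps $\psi$ from polynomials in the variables to polynomials in the parameters, with degree at most $d(q)$ in each letter $q$ on both sides.
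Extend $\psi$ linearly over the polynomial ring in the parameters.
We say that $\psi$ \emph{satisfies} an equation $f$ if $\psi(fh) = 0$ for every $h$ in the domain of $\psi$ that has degree at most $d(q) - 1$ in each variable $q$ of the support of $f$.
A \emph{solution} is a map satisfying all equations.
\end{definition}

Equivalently, $\psi$ is an element of
\begin{equation}\label{eq:tensor}
  \bigotimes_{q \text{ variable}} \Sym^{d(q)} V \ \otimes \bigotimes_{t \text{ parameter}} \C[t]_{\leq d(t)} .
\end{equation}
The tensor $\omega^{\otimes d(q)}$ is evaluation at $\omega \in V$ after homogenizing in $q$.
So a product of such tensors satisfies $f$ whenever the homogenization of $f$ vanishes at the vectors in question.
Since $\C[t]_{\leq d} \cong \Sym^d V^*$, we may change the coordinate of any letter by an element of $\GL(V)$, and this carries solutions to solutions.
The systems with a nonzero solution form a Zariski closed set, as in Lemma \ref{lem:generic}.

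Variables are simulated by a standard device \cite{Bra06}, \cite[Section 2]{BMR10}.
Take a path $q_1, \dots, q_d$ with general clauses.
They are nondegenerate bilinear forms, so successive changes of basis turn them into $q_i - q_{i+1}$, and the satisfying states are the symmetric tensors.
These are the functionals on polynomials of degree at most $d$ in one indeterminate $q$.
A further clause through any $q_i$ acts on them as the equation obtained by writing $q$ for $q_i$.

\subsection{A gadget for parameters}
The space that simulates a parameter is
\[
  K_d = \bigl\{ (\varphi, t\varphi) \bigm| \varphi \in \C[t]_{\leq d} \bigr\} \leq V \otimes \C[t]_{\leq d+1},
\]
one of the singular blocks in Kronecker's classification of matrix pencils.
It is the image of a $\GL(V)$-equivariant map $\Sym^d V^* \to V \otimes \Sym^{d+1} V^*$.
Hence a change of basis in the first factor can be undone by one in the second.

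Consider a hypergraph with a distinguished vertex $t$, its \emph{terminal}.
We say that it \emph{realizes} $K_d$ if, for general clauses, its space of satisfying states is $(\Id \otimes \iota)K_d$ for some injective linear map $\iota$ from $\C[t]_{\leq d+1}$ to the states of the other vertices.
Suppose such a gadget is attached to another hypergraph at $t$.
The states satisfying the gadget are the pairs $(\varphi, t\varphi)$, where $\varphi$ is now a polynomial of degree at most $d$ with values in the states of the vertices outside the gadget.
Such a pair satisfies a clause $f_0 + t f_1$ precisely when $\varphi(t)$ satisfies $f_0 + tf_1$ for every value of $t$.
So $t$ has become a parameter of degree $d$.

\begin{lemma}\label{lem:parameter}
For every $d \geq 1$ one can construct, in time polynomial in $d$, a simple hypergraph that realizes $K_d$.
Its edges have sizes two and three, its degrees are at most four, and its terminal has degree at most three.
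\end{lemma}

\begin{proof}
We construct $K_1$, and then show how to double $d$ and how to lower it.

For $K_1$, take a path $t_1, t_2, t_3$ with terminal $t_1$, one more vertex $c$, and the three edges $\{t_i, t_j, c\}$ with $i < j$.
The satisfying states form the space $L$ of functionals $\psi$ on polynomials of bidegree at most $(3,1)$ in $(t,c)$ that kill $F_i$ and $tF_i$, where $F_1, F_2, F_3$ are general of bidegree $(2,1)$.
The two components of $\psi$ at the terminal are $X_0\psi = \psi(\,\cdot\,)$ and $X_1\psi = \psi(t\,\cdot\,)$.
They lie in the space $Y$ of functionals on polynomials of bidegree at most $(2,1)$ that kill the $F_i$.
We always have $\dim L \geq 2$ and $\dim Y \geq 3$.
It is therefore an open condition that both are equalities and that every nontrivial combination of $X_0, X_1 \colon L \to Y$ is injective.
The condition holds for $(F_1, F_2, F_3) = (1, t^2c, t^2 - c)$.
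Indeed, $\psi$ is then determined by $\alpha = \psi(t^2)$ and $\beta = \psi(t^3)$, and the values of $X_0\psi$ and $X_1\psi$ at $t, t^2, tc$ are $(0, \alpha, \beta)$ and $(\alpha, \beta, 0)$.

Whenever the condition holds, the images of $X_0$ and $X_1$ are distinct planes, since a pencil of square matrices has a singular member.
So there are nonzero $\psi_0, \psi_1 \in L$ with $X_1\psi_0 = X_0\psi_1$, and the injectivity makes them independent.
Naming them $1, t$ and naming $X_0\psi_0, X_1\psi_0, X_1\psi_1$ as $1, t, t^2$ identifies $L$ with $K_1$.

To double, let $s$ be the terminal of a gadget realizing $K_d$.
Add vertices $t, t'$ and edges $\{t,t'\}$ and $\{t,t',s\}$, and make $t$ the terminal.
We have a variable $t$ of degree two and a parameter $s$ of degree $d$, subject to one equation that is a general pencil of quadrics in $t$.
Such a pencil is spanned by two squares, so in suitable coordinates the equation is $t^2 - s$.
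A solution is given by $\alpha = \psi(1)$ and $\beta = \psi(t)$ in $\C[s]$ with $\deg \alpha \leq d-1$ and $\deg \beta \leq d$.
Its two components at the terminal are $(\alpha, \beta)$ and $(\beta, s\alpha)$.
The isomorphism
\[
  (\C[s]_{\leq d})^2 \longrightarrow \C[t]_{\leq 2d+1}, \qquad (\alpha, \beta) \longmapsto t\alpha(t^2) + \beta(t^2),
\]
sends them to $\varphi$ and $t\varphi$, where $\varphi$ ranges over $\C[t]_{\leq 2d}$.
So the new gadget realizes $K_{2d}$.

Finally, attach to the terminal of a gadget realizing $K_d$ a path with $\ell < d$ new vertices.
In suitable bases, the polynomial families satisfying the path are $(1,t)^{\otimes \ell}\varphi(t)$ with $\deg \varphi \leq d - \ell$, so the result realizes $K_{d - \ell}$.
To reach a given $d$, double until the least power of two that is at least $\max(d,2)$, and then lower.
The bounds on the degrees are read off from the construction.
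\end{proof}

\begin{proposition}\label{prop:simulation}
Given a pattern with its degrees written in unary, one can construct in polynomial time a simple hypergraph, with edges of sizes two and three and degrees at most four, that is generically satisfiable if and only if every system on the pattern has a nonzero solution.
\end{proposition}

\begin{proof}
Replace each variable $q$ by a path with $d(q)$ vertices and each parameter by the gadget of Lemma \ref{lem:parameter}.
For each support add an edge, using the terminal for a parameter and some vertex of the path for a variable.
We can do this so that each vertex of a path is used at most twice.

Fix general clauses on the paths and gadgets.
After the changes of basis described above, the choices of clauses on the remaining edges correspond bijectively to systems, and satisfying states correspond to solutions.
If some system has no nonzero solution, this gives an unsatisfiable instance.
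If every system has one, then a dense set of instances is satisfiable, and Lemma \ref{lem:generic} applies.
\end{proof}

\section{Cycles of independent transversals}\label{sec:cycles}

We now establish the hardness of the problem that will be encoded.
It is a special case of the clique homology problem of \cite{Rud24}.
We need hardness for this special case, so we give a direct proof.

The \emph{solution graph} of a formula in conjunctive normal form has the satisfying assignments as vertices, two of them being adjacent if they differ in one variable.
Gopalan, Kolaitis, Maneva and Papadimitriou \cite{GKMP09} proved that it is $\PSPACE$-complete to decide whether the solution graph of a $3$-CNF formula $\phi_0$ has more than one component.
Put
\[
  \phi(y, y', \mu) = \phi_0(y) \wedge \phi_0(y') \wedge \bigwedge_i \bigl(\mu \Rightarrow (y_i \Leftrightarrow y_i')\bigr).
\]
A solution $(y,y',0)$ is connected to one with $\mu = 1$ exactly when $y$ and $y'$ lie in the same component for $\phi_0$.
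So it is $\PSPACE$-hard to decide, for a CNF formula $\phi$ with a marked variable $\mu$, whether some component has $\mu = 0$ throughout.
We may assume that each disjunction of $\phi$ is nonempty and contains no variable twice.

\subsection{Counters}
The first step is to make every constraint depend on at most two coordinates.
A \emph{counter} $\xi$ takes values in an interval $\{0, \dots, l\}$.
Its \emph{gate} $i$, for $1 \leq i \leq l$, separates the values $i-1$ and $i$, and the two \emph{tests} at this gate are $\xi < i$ and $\xi \geq i$.

A variable of $\phi$ with $a$ negative and $b$ positive occurrences receives a counter with $2a + 2b + 1$ gates.
Call gate $2a+1$ the \emph{middle}.
Divide the gates below it into consecutive pairs, one for each negative occurrence, and those above it into consecutive pairs, one for each positive occurrence.
If the occurrence $o$ has the gates $i$ and $i+1$, define two tests by
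\[
  (\lambda_o, \gamma_o) =
  \begin{cases}
    (\xi \geq i+1, \ \xi < i) & \text{if $o$ is positive},\\
    (\xi < i, \ \xi \geq i+1) & \text{if $o$ is negative}.
  \end{cases}
\]
They never hold together, and they both fail only at $\xi = i$.
A disjunction $C$ of $\phi$ with occurrences $o_1, \dots, o_l$ receives a counter $s_C$ with $l$ gates, together with the \emph{conditions}
\[
  \lambda_{o_1} \vee \dots \vee \lambda_{o_l}
  \qquad \text{and} \qquad
  (s_C < i) \vee \gamma_{o_i} \quad \text{for } 1 \leq i \leq l .
\]
The first is its \emph{main condition} and the others are \emph{guards}.
Each gate is used in at most one condition, and the tests in a condition concern different counters.

A \emph{configuration} assigns values to all counters.
A \emph{move} takes one counter across one gate, in either direction.
It is allowed if the gate is unused, or if another test in the condition using that gate holds.
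Moves divide the configurations into \emph{classes}.
A configuration is \emph{bad} if it violates a guard, if some $s_C$ has its largest value, or if the counter of $\mu$ is above its middle gate.

\begin{lemma}\label{lem:counters}
Some class contains no bad configuration if and only if some component of the solution graph of $\phi$ has $\mu = 0$ throughout.
\end{lemma}

\begin{proof}
Call a configuration \emph{valid} if it satisfies all main conditions.
Project it to the assignment in which a variable is true when its counter is above the middle.
The test $\lambda_o$ implies that the literal $o$ is true in the projection, so valid configurations project to solutions of $\phi$.

Take a component on which $\mu = 0$, and consider the configurations that satisfy all conditions and project into it.
Such configurations exist, for we may give the counters of the variables extreme values and put every $s_C = 0$.
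An allowed move preserves all conditions and changes the projection in at most one variable, so these configurations form a union of classes.
None is bad, since a maximal $s_C$ would force all $\gamma_{o_i}$ and violate the main condition of $C$.

Conversely, let $S$ be a class with no bad configuration, and let $S_0$ consist of its members in which every $s_C$ is zero.
Since the guards hold, we can always lower $s_C$, so $S_0$ is nonempty.
Every configuration in $S_0$ is valid.
Indeed, if all $\lambda_{o_i}$ fail for some $C$, then each $\gamma_{o_i}$ holds or can be made to hold by crossing its gate, which is allowed as $s_C = 0$.
After that $s_C$ can rise to its largest value, which is bad.

While all $s_C$ are zero, every step of the counter of a variable between two valid configurations is an allowed move.
Starting in $S_0$, we may therefore push all these counters away from the middle to their extreme values.
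Suppose that flipping a variable in the projection gives another solution.
Then each disjunction containing this variable has another true literal, so its counter can travel to the opposite extreme through valid configurations.
Hence the projection of $S_0$ contains a whole component, and $\mu = 0$ on it.
\end{proof}

\subsection{Differences}
A class without bad configurations exists exactly when some nonzero function on configurations is invariant under moves and vanishes on the bad ones.
This is how connectivity enters stoquastic satisfiability \cite{BT09}.
Taking differences in each coordinate turns such a function into a cycle.

\begin{proposition}\label{prop:hard}
It is $\PSPACE$-hard to decide whether a partitioned graph has a nonzero transversal cycle.
\end{proposition}

\begin{proof}
For a counter with values in $\{0, \dots, l\}$, define functionals on functions of that counter by
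\[
  \delta_0 = \ev_0, \qquad \delta_i = \ev_i - \ev_{i-1} \quad (1 \leq i \leq l), \qquad \delta_{l+1} = -\ev_l .
\]
They span the dual space, and their only linear relation is that they sum to zero.
Let there be $n$ counters, and let $P_y$ be the index set $\{0, \dots, l+1\}$ of the $y$-th one.
The formula
\[
  x(j_1, \dots, j_n) = (\delta_{j_1} \otimes \dots \otimes \delta_{j_n}) F
\]
identifies the functions $F$ on configurations with the functions $x$ satisfying \eqref{eq:cycle}.

The evaluations at the values $\xi < i$ span the same space as the $\delta_j$ with $j < i$.
Those at the values $\xi \geq i$ span the same space as the $\delta_j$ with $j > i$.
The bad configurations form a union of sets, each defined by one test or by two tests on different counters.
Invariance under the moves across gate $i$ says that $\delta_i F$ vanishes identically if the gate is unused, and otherwise that it vanishes wherever one of certain tests on other counters holds.
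So the requirements on $F$ amount to polynomially many equations of the forms $\delta_j F = 0$ and $(\delta_j \otimes \delta_{j'})F = 0$, where the functionals are applied in one coordinate or in two different ones.

These say that $x$ vanishes on the transversals containing $j$, or on those containing both $j$ and $j'$.
In the first case delete $j$, and in the second join $j$ to $j'$.
Make each part a clique.
If some part has fewer than two vertices left, then $x = 0$ is forced and we output a fixed negative instance.
The result now follows from Lemma \ref{lem:counters}.
\end{proof}

\section{From cycles to solutions}\label{sec:complete}

We attach a pattern to a partitioned graph, and show that a transversal cycle solves every system on it.
We begin with the piece that represents an edge.

\subsection{Couplers}
Let $z$ and $z'$ be variables of degrees two and one, and let $Z = \Sym^2 V \otimes V$ be the six-dimensional space of functionals on polynomials in them.
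A multiaffine polynomial $F(z,z')$ defines a map $Z \to \C^2$ by $\zeta \mapsto (\zeta(F), \zeta(zF))$, which we also denote by $F$.
A \emph{coupler} is a pair of equations
\[
  E = F_0 + wF_1, \qquad E' = F_0' + w'F_1',
\]
where $w$ and $w'$ are two further variables.
For $\omega = (\omega_0, \omega_1) \in V$ put $E(\omega) = \omega_0F_0 + \omega_1F_1$, define $E'(\omega')$ in the same way, and let
\[
  Z(\omega, \omega') = \ker E(\omega) \cap \ker E'(\omega') \leq Z .
\]
We call $(1,0)$ and $(0,1)$ the \emph{base points} of $V$.

The next lemma says that the coupler can follow either of $\omega, \omega'$ linearly while the other rests at a base point, but cannot follow both of them bilinearly.

\begin{lemma}\label{lem:coupler}
A general coupler has the following properties.
\begin{enumerate}[(i)]
\item For each base point $\omega'$ there is an injective linear map $\iota \colon V \otimes \C^2 \to Z$ with $Z(\omega, \omega') = \iota(\omega \otimes \C^2)$ for all $\omega \neq 0$.
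The same holds with the roles of $\omega$ and $\omega'$ exchanged.
\item There is no nonzero polynomial map $\zeta \colon \C^2 \to Z$ of bidegree at most $(1,1)$ with $\zeta(\tau, \tau') \in Z\bigl((1,\tau), (1,\tau')\bigr)$ for all $\tau, \tau'$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is an open condition that $(F_0, F_1, E'(\omega')) \colon Z \to (\C^2)^3$ is an isomorphism.
It holds when these three polynomials are $z$, $z'$ and $1 + zz'$, because
\[
  z, \quad z^2, \quad z', \quad zz', \quad 1 + zz', \quad z + z^2z'
\]
are linearly independent.
When it holds, let $\iota(\omega \otimes \lambda)$ be the preimage of $(-\omega_1\lambda, \omega_0\lambda, 0)$.
This proves (i).

Property (ii) says that a certain linear map is injective, so it is open too, and one example suffices.
Take $E = z' - wz$ and $E' = z' - 1 - w'z(z'+1)$.
With $\alpha_i = \zeta(z^i)$ and $\beta_i = \zeta(z^iz')$ for $0 \leq i \leq 2$, the equations read
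\[
  \beta_0 = \tau\alpha_1, \quad
  \beta_1 = \tau\alpha_2, \quad
  \beta_0 - \alpha_0 = \tau'(\beta_1 + \alpha_1), \quad
  \beta_1 - \alpha_1 = \tau'(\beta_2 + \alpha_2).
\]
By the degree bound, the first two show that $\alpha_1$ and $\alpha_2$ do not depend on $\tau$.
The third shows that $\tau\alpha_2 + \alpha_1$ does not depend on $\tau'$, so $\alpha_1$ and $\alpha_2$ are constants.
By the fourth, $\tau'$ divides $\tau\alpha_2 - \alpha_1$, so both constants vanish.
The equations now give $\zeta = 0$.
\end{proof}

\subsection{The pattern of a partitioned graph}\label{subsec:pattern}
Let $\Gamma$ be a partitioned graph with $N$ vertices, and let $\Delta_j \geq 1$ be the degree of the vertex $j$.
Put
\[
  B_j = 2\Delta_j, \qquad M = 2N, \qquad D = 5N^3,
\]
so that $B_j < M$.
When working within one part, we number its vertices $1, \dots, m$, and we define $a_j$ by
\begin{equation}\label{eq:balance}
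  a_j + (m - j) + B_j = D .
\end{equation}
Since $N \geq 2$, we have
\begin{equation}\label{eq:room}
  a_j \geq 5N^3 - 3N \geq m(m+1)M + 2M .
\end{equation}
The pattern of $\Gamma$ has three kinds of supports.
\begin{itemize}
\item Each vertex $j$ has variables $u_j$ and $w_j$ of degrees $a_j$ and $\Delta_j$, and a parameter $t_j$ of degree $B_j$.
The equation on the support $\{w_j, u_j, t_j\}$ is the \emph{switch} at $j$.
\item Each edge $e = jj'$ has variables $z_e$ and $z_e'$ of degrees two and one.
The equations on the supports $\{w_j, z_e, z_e'\}$ and $\{w_{j'}, z_e, z_e'\}$ form the \emph{coupler} of $e$, whose spaces we denote by $Z_e(\omega, \omega')$.
\item Each part has its own variables $c_1, \dots, c_{m-1}$ of degree one, and a parameter $r = c_m$ of degree $D - 1$.
The equations on the supports $\{u_1, c_1\}$ and $\{c_{i-1}, u_i, c_i\}$ for $2 \leq i \leq m$ form the \emph{chain} of the part.
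\end{itemize}
We write $r_y$ for the parameter $r$ of the part $P_y$.
The pattern meets the requirements of Definition \ref{def:pattern}, and its degrees are polynomial in $N$.

\subsection{Cancelling the poles}

\begin{proposition}\label{prop:complete}
If $\Gamma$ has a nonzero transversal cycle, then every system on its pattern has a nonzero solution.
\end{proposition}

\begin{proof}
It suffices to treat a dense set of systems.
A general element of $V^{\otimes 3}$ is carried by $\GL(V)^3$ to the GHZ tensor \cite{DVC00}, which in our notation is equivalent to $w - tu$.
Different switches have disjoint supports.
So we may assume that each switch is $w_j - t_ju_j$ and that the other equations are general.

Fix a part.
If all its $u_i$ are set to zero, the chain determines values of $c_1, \dots, c_m$ one after another.
Translate these letters so that the values are zero.
Each equation of the chain now has constant term zero, and by generality each of its letters occurs in its linear part.

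For a vertex $j$ of the part we construct a solution of the chain in which $u_j$ is the only one of the $u_i$ that varies with $r$.
Give the vector $(1,0)$ to the $u_i$ with $i \neq j$ and to the $c_i$ with $i < j$, which takes care of the first $j-1$ equations.
Each remaining equation becomes $\alpha q + \beta q' + \gamma qq'$ with $\alpha\beta \neq 0$, where $q, q'$ are consecutive in the list $u_j, c_j, \dots, c_m$.
If $q'$ has the vector $(\omega_0, \omega_1)$, this equation is solved by giving $q$ the vector
\[
  \bigl(\omega_0 + \gamma\omega_1/\alpha, \ -\beta\omega_1/\alpha\bigr).
\]
Starting with $(1,r)$ for $c_m$, we obtain vectors for $c_{m-1}, \dots, c_j, u_j$ that have degree one in $r$ and equal $(1,0)$ at $r = 0$.
The vector of $u_j$ is $(1 + \kappa r, \kappa' r)$ with $\kappa' \neq 0$.
The switch at $j$ is solved by giving $w_j$ the vector
\[
  \omega^{(j)} = (1 + \kappa r, \ \kappa' r t_j),
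\]
and the other switches of the part are solved by giving $(1,0)$ to $w_i$.

For each edge $e$ fix a nonzero $\zeta_e \in Z_e\bigl((1,0),(1,0)\bigr)$.
Let $j$ be an endpoint of $e$.
By Lemma \ref{lem:coupler}(i) there is a linear map $\zeta_{e,j} \colon V \to Z$ sending $(1,0)$ to $\zeta_e$, such that $\zeta_{e,j}(\omega)$ solves the coupler when $w_j$ has the vector $\omega$ and the other endpoint has $(1,0)$.

Now let $J$ be an independent transversal.
In every part take the vectors just constructed for the entry of $J$, and raise the vector of each variable to the tensor power given by its degree.
An edge $e$ has at most one endpoint $j$ in $J$.
Take $\zeta_{e,j}(\omega^{(j)})$ for $e$ if there is such an endpoint, and $\zeta_e$ otherwise.
Let $\Psi_J$ be the tensor product of all these.
It satisfies every equation.
For $j \in J$ the vector $\omega^{(j)}$ enters $2\Delta_j = B_j$ times, so $\Psi_J$ has degree at most $B_j$ in $t_j$, and it does not depend on the other $t_i$.
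By \eqref{eq:balance} it has degree at most $D$ in each $r_y$.
At $r_y = 0$ it does not depend on the entry of $J$ in $P_y$.

Let $x$ be a nonzero transversal cycle.
By the last observation and \eqref{eq:cycle}, the sum $\sum_J x(J)\Psi_J$ vanishes at $r_y = 0$ for each $y$.
Hence
\[
  \psi = \frac{1}{r_1 \cdots r_n} \sum_J x(J)\,\Psi_J
\]
is a polynomial of degree at most $D-1$ in each $r_y$, and it is a solution.
To see that it is nonzero, fix $J$ with $x(J) \neq 0$.
For every $j \in J$, apply the functional $(\omega_0, \omega_1) \mapsto \omega_1$ to one tensor factor of $u_j$.
This kills $\Psi_{J'}$ for $J' \neq J$, and it does not kill $\Psi_J$, because $\kappa' \neq 0$ and every factor of $\Psi_J$ is nonzero.
\end{proof}

\begin{example}
Let $\Gamma$ consist of one part with two vertices.
Its transversal cycles are the multiples of $(1,-1)$, and the solution above is the difference quotient $(\Psi_1 - \Psi_2)/r$ of two families that meet at $r = 0$.
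\end{example}

\section{From solutions to cycles}\label{sec:sound}

For the converse we need only one system on the pattern of $\Gamma$.
Throughout this section the couplers are as in Lemma \ref{lem:coupler}, and the switches and chains are
\begin{equation}\label{eq:special}
  (1 - u_j)w_j - t_ju_j
  \qquad \text{and} \qquad
  c_i - c_{i-1} - u_i,
\end{equation}
with $c_0 = 0$.
Thus a chain computes the sum $r = u_1 + \dots + u_m$.
Clauses that perform arithmetic on product states are used in \cite{AGR26}.
Here we have to control the entangled solutions as well.

We will modify solutions step by step, so we work with \emph{tensors} in a product like \eqref{eq:tensor} in which some letters may be missing, the degrees of the $u_j$ may be lowered, and there is one extra factor, an arbitrary vector space.
A linear map applied to factors outside the support of an equation preserves that equation.
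For a polynomial $h$ in the $u_j$ we write $h\psi$ for the tensor $\psi(h\,\cdot\,)$, in which the degree of each $u_j$ is lowered by its degree in $h$.
It satisfies every equation that $\psi$ does.

If $q$ is a variable of degree $d$ in a tensor $\psi$, the two \emph{contractions} of $\psi$ in $q$ are $\psi^0 = \psi(\,\cdot\,)$ and $\psi^1 = \psi(q\,\cdot\,)$, both taken on polynomials of degree at most $d-1$ in $q$.
We say that $q$ is \emph{pinned} at a nonzero $\omega \in V$ if $\omega_0\psi^1 = \omega_1\psi^0$.
This is equivalent to $\psi = \omega^{\otimes d} \otimes \psi'$ for a tensor $\psi'$ without $q$.

\subsection{Switches}
Let $\psi$ satisfy the switch $(1-u)w - tu$, where $u$ has degree $a$ and $t$ has degree $B < a$.
The polynomials $u^\nu(1-u)^{a-\nu}$ with $0 \leq \nu \leq a$ form a basis of $\C[u]_{\leq a}$.
So $\psi$ is determined by the tensors
\[
  \psi_{\nu,s} = \text{coefficient of } t^s \text{ in } \psi\bigl(u^\nu(1-u)^{a-\nu}\,\cdot\,\bigr),
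\]
which no longer contain $u$ or $t$, and which vanish unless $0 \leq s \leq B$.

\begin{lemma}\label{lem:switch}
In this situation the following hold.
\begin{enumerate}[(i)]
\item If $\psi \neq 0$, then in some nonzero $\psi_{\nu,s}$ the variable $w$ is pinned at a base point.
\item If $B < \ell < a$, then in $\sum_{s=0}^{B} \psi_{\ell-s,s}\,\tau^s$ the variable $w$ is pinned at $(1,\tau)$ for all $\tau \in \C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiply the switch by $u^\nu(1-u)^{a-1-\nu}$ and compare coefficients of $t^s$.
In terms of contractions in $w$, this gives
\begin{equation}\label{eq:diagonal}
  \psi^1_{\nu,s} = \psi^0_{\nu+1,s-1} \qquad \text{for } 0 \leq \nu < a \text{ and } s \in \Z .
\end{equation}

For (i), choose a diagonal $\nu + s = \ell$ containing a nonzero $\psi_{\nu,s}$.
If $\ell < a$, take its nonzero term with the largest $\nu$.
Then $\nu < a$, and \eqref{eq:diagonal} gives $\psi^1_{\nu,s} = 0$.
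If $\ell \geq a$, take the one with the smallest $\nu$.
Then $\nu \geq a - B \geq 1$, and $\psi^0_{\nu,s} = \psi^1_{\nu-1,s+1} = 0$.

For (ii), we need \eqref{eq:diagonal} with $\nu = \ell - s$ for $0 \leq s \leq B+1$.
The assumption on $\ell$ puts all these $\nu$ in the range $0 \leq \nu < a$.
\end{proof}

The first part lets us put the neighbours of a vertex at base points.
Each coupler then adds one to the degree of a family in which that vertex varies.

\begin{lemma}\label{lem:degree}
Let $\Phi$ be a nonzero polynomial family of tensors satisfying all couplers.
Whenever $\Phi$ is assumed to satisfy the switch at $i$, assume also that $u_i$ has degree at least $M$.
\begin{enumerate}[(i)]
\item Suppose $\Phi(\tau)$ satisfies the switches away from $j$, and $w_j$ is pinned at $\omega + \tau\omega'$, where $\omega, \omega'$ are linearly independent.
Then $\deg_\tau \Phi \geq B_j$.
\item Suppose $j$ and $j'$ are adjacent, $\Phi(\tau, \tau')$ satisfies the switches away from $j$ and $j'$, and $w_j$ and $w_{j'}$ are pinned at $(1,\tau)$ and $(1,\tau')$.
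Then $\deg_\tau \Phi > B_j$ or $\deg_{\tau'} \Phi > B_{j'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard the polynomials in $\tau$ and $\tau'$ as part of the extra factor, and apply Lemma \ref{lem:switch}(i) at each of the other vertices $i$ in turn.
Each step acts only on the factors of $u_i$ and $t_i$.
It keeps the family nonzero, preserves the remaining equations and all pins, and does not raise the degrees in $\tau$ and $\tau'$.
So we may assume that all the other $w_i$ are pinned at base points.

In (i), put $\omega(\tau) = \omega + \tau\omega'$.
The factor of $w_j$ in $\Phi(\tau)$ is $\omega(\tau)^{\otimes \Delta_j}$.
By Lemma \ref{lem:coupler}(i), the factor of each of the $\Delta_j$ edges at $j$ is confined to a subspace $\iota(\omega(\tau) \otimes \C^2)$.
Up to an injective linear map independent of $\tau$, we therefore have
\[
  \Phi(\tau) = \omega(\tau)^{\otimes B_j} \otimes \lambda(\tau).
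\]
Applying the functional that is $1$ on $\omega$ and $0$ on $\omega'$ to the first $B_j$ factors shows that $\lambda$ is a polynomial.
It is nonzero, so $\deg_\tau \Phi = B_j + \deg_\tau \lambda \geq B_j$.

In (ii), apply the same reasoning to all edges at $j$ or $j'$ other than $e = jj'$.
It gives
\[
  \Phi(\tau,\tau') = (1,\tau)^{\otimes (B_j - 1)} \otimes (1,\tau')^{\otimes (B_{j'} - 1)} \otimes \lambda(\tau,\tau'),
\]
where $\lambda$ is a nonzero polynomial with $\lambda(\tau,\tau') \in Z_e\bigl((1,\tau),(1,\tau')\bigr) \otimes Y$ for a fixed space $Y$.
If the conclusion failed, $\lambda$ would have bidegree at most $(1,1)$.
Applying a suitable functional on $Y$ would then contradict Lemma \ref{lem:coupler}(ii).
\end{proof}

Call a tensor an \emph{outer solution} if it satisfies all switches and couplers, with every $u_j$ of degree at least $M$.
Put
\[
  g(u) = u^M(1-u)^M \qquad \text{and} \qquad g_j = g(u_j).
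\]
The following corollary is what will restrict our cycle to independent transversals.

\begin{corollary}\label{cor:exclusion}
Let $\psi$ be an outer solution, and let $j$ and $j'$ be adjacent vertices such that $u_j$ and $u_{j'}$ have their original degrees.
Then $g_jg_{j'}\psi = 0$.
\end{corollary}

\begin{proof}
The multiples of $g$ of degree at most $a_j$ are spanned by the $u^\nu(1-u)^{a_j-\nu}$ with $M \leq \nu \leq a_j - M$.
For such $\nu$ and $0 \leq s \leq B_j$, the number $\ell = \nu + s$ satisfies $B_j < \ell < a_j$.
Take such $\nu, s$ at $j$ and such $\nu', s'$ at $j'$, and apply Lemma \ref{lem:switch}(ii) first at $j$ and then at $j'$.
The result is a family $\Phi(\tau, \tau')$ of bidegree at most $(B_j, B_{j'})$, with the equations and pins required in Lemma \ref{lem:degree}(ii).
So it is zero.
In particular its coefficient $(\psi_{\nu,s})_{\nu',s'}$ is zero, and these coefficients determine $g_jg_{j'}\psi$.
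\end{proof}

\subsection{Residues}
Fix a part $P = \{1, \dots, m\}$, and put
\[
  p(r) = \prod_{l=0}^{m} (r - l)^{mM}, \qquad K = \deg p = m(m+1)M .
\]
The ring $\C[u_1, \dots, u_m]/(g_1, \dots, g_m)$ is the product of its local rings at the points $\sigma \in \{0,1\}^m$.
In such a local ring each $(u_i - \sigma_i)^M$ vanishes, and hence so does the $mM$-th power of $\sum_i (u_i - \sigma_i)$.
So $p(u_1 + \dots + u_m)$ lies in the ideal $(g_1, \dots, g_m)$.
Dividing it successively by $g_1, \dots, g_m$ leaves no remainder and does not raise the total degree, so
\begin{equation}\label{eq:partition}
  p(u_1 + \dots + u_m) = \sum_{j \in P} g_j b_j
\end{equation}
with polynomials $b_j$ such that each $g_jb_j$ has total degree at most $K$.

Let $\psi$ be a tensor in which the letters $u_i$ and $c_i$ of $P$ have their original degrees.
For $j \in P$ define $T_j\psi$ by
\[
  (T_j\psi)(h) = \psi(g_jb_jh) \bmod p(r),
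\]
where $h$ does not involve the $c_i$ of $P$ and has degree at most $2M$ in each $u_i$ with $i \in P$.
This makes sense because $K + 2M \leq a_i$ by \eqref{eq:room}.
We move $\C[r]/(p)$ into the extra factor.
The operator $T_j$ acts only on the factors of the letters in the chain of $P$, and its target is the same for all $j \in P$.
It takes outer solutions to outer solutions, it preserves the chains of the other parts, and it commutes with their operators.

\begin{lemma}\label{lem:residue}
Let $\psi$ be a nonzero outer solution that satisfies the chain of $P$, with the original degrees in its letters.
Then $\sum_{j \in P} T_j\psi = 0$, and $T_j\psi \neq 0$ for some $j \in P$.
\end{lemma}

\begin{proof}
Adding the equations of the chain gives $\psi\bigl((r - \sum_i u_i)h\bigr) = 0$ whenever $h$ does not involve the $c_i$ and has degree less than $a_i$ in each $u_i$.
The difference $p(r) - p(\sum_i u_i)$ is $r - \sum_i u_i$ times a polynomial of degree $K - 1$.
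So \eqref{eq:room} and \eqref{eq:partition} give $\sum_j \psi(g_jb_jh) = p(r)\psi(h)$ for all $h$ in the domain of $T_j\psi$.
This is the first assertion.

For the second we use the following observation.
If $\chi \neq 0$ and $g_i\chi = 0$, multiply $\chi$ by the linear factors of $g_i$ one at a time, and stop just before it vanishes.
This gives a divisor $h_i$ of $g_i$ such that $h_i\chi \neq 0$ and $u_i$ is pinned in $h_i\chi$ at $(1,\sigma_i)$ with $\sigma_i \in \{0,1\}$.
By \eqref{eq:room} the degree of $u_i$ is still at least $M$.
Multiplying by polynomials in the other variables preserves the pin.

Suppose that $g_i\psi = 0$ for all $i \in P$.
Then we obtain a nonzero tensor satisfying the chain in which all these $u_i$ are pinned.
The chain pins $c_1, \dots, c_{m-1}$ in turn, and its last equation says that multiplication by $r - \sum_i \sigma_i$ kills the tensor.
This is impossible for a nonzero polynomial in $r$.

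So $g_j\psi \neq 0$ for some $j \in P$, and we claim that $T_j\psi \neq 0$.
Since $P$ is a clique, Corollary \ref{cor:exclusion} gives $g_ig_j\psi = 0$ for all other $i \in P$.
By the observation there is a product $h = \prod_{i \neq j} h_i$ such that $\chi = hg_j\psi$ is nonzero and has $u_i$ pinned at $(1,\sigma_i)$ for all $i \in P \setminus \{j\}$.
Put
\[
  \rho = r - \sum_{i \neq j} \sigma_i .
\]
Read the chain from both ends, for each value of $r$.
It pins $c_i$ at a constant vector for $i < j$, it pins $c_i$ at $(1, r - \sigma_{i+1} - \dots - \sigma_m)$ for $j \leq i < m$, and it pins $u_j$ at $(1,\rho)$.
Thus $\chi$ is the product of the vectors of the $c_i$, the tensor $(1,\rho)^{\otimes (a_j - 2M)}$, and a tensor $\varphi(r)$.
Here $\varphi$ is the restriction of $\chi$ to polynomials not involving $u_j$ or the $c_i$, so it is a nonzero polynomial in $r$.
As $\chi$ has degree at most $D-1$ in $r$, equation \eqref{eq:balance} gives
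\begin{equation}\label{eq:degphi}
  \deg_r \varphi \leq D - 1 - (a_j - 2M) - (m - j) = B_j - 1 + 2M .
\end{equation}

Assume that $T_j\psi = 0$.
Let $u^*$ be the point with coordinates $u_j = \rho$ and $u_i = \sigma_i$ for $i \neq j$.
For every $h'$ not involving the $u_i$ and $c_i$ of $P$, the polynomial
\[
  b_j(u^*)\,\varphi(h') = \chi(b_jh') = \psi(g_jb_jhh')
\]
is then divisible by $p(r)$.
On the other hand, evaluating \eqref{eq:partition} at $u^*$ gives $p(r) = g(\rho)\,b_j(u^*)$.
So $g(\rho)$ divides $\varphi(h')$.
The remaining $u_i$ of $P$ are pinned at constant vectors, and therefore $g(\rho)$ divides $\varphi$.
By \eqref{eq:degphi}, the quotient $\varphi/g(\rho)$ has degree at most $B_j - 1$ in $\rho$.

Substitute for $t_j$ a number $\theta \neq 0$ at which this quotient is nonzero, and call the result $\Phi(\rho)$.
It satisfies all couplers and the switches away from $j$.
The switch at $j$, with $u_j$ pinned at $(1,\rho)$, says that $w_j$ is pinned in $\Phi(\rho)$ at
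\[
  (1 - \rho, \ \theta\rho) = (1,0) + \rho\,(-1,\theta).
\]
Lemma \ref{lem:degree}(i) now gives $\deg_\rho \Phi \geq B_j$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:sound}
If the system \eqref{eq:special}, with couplers as in Lemma \ref{lem:coupler}, has a nonzero solution, then $\Gamma$ has a nonzero transversal cycle.
\end{proposition}

\begin{proof}
Let $\psi$ be a nonzero solution, and put
\[
  X(j_1, \dots, j_n) = T_{j_n} \cdots T_{j_1}\psi
\]
for every transversal.
All these tensors lie in the same vector space.
Applying the second assertion of Lemma \ref{lem:residue} to $P_1, \dots, P_n$ in turn produces a transversal $J$ with $X(J) \neq 0$.
Operators of different parts commute, so the first assertion shows that $X$ satisfies \eqref{eq:cycle}.
If $j$ and $j'$ are adjacent vertices of different parts, then $g_jg_{j'}\psi = 0$ by Corollary \ref{cor:exclusion}, and hence $T_jT_{j'}\psi = 0$.
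So $X$ is supported on independent transversals.
Composing it with a linear functional that is nonzero on $X(J)$ gives the required cycle.
\end{proof}

\section{Completeness for polynomial space}\label{sec:main}

\subsection{The main theorems}
It remains to put the pieces together.

\begin{theorem}\label{thm:reduction}
Given a partitioned graph $\Gamma$, one can construct in polynomial time a simple hypergraph, with edges of sizes two and three and maximum degree at most four, that is generically satisfiable if and only if $\Gamma$ has a nonzero transversal cycle.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:complete} and \ref{prop:sound}, $\Gamma$ has a nonzero transversal cycle if and only if every system on the pattern of Section \ref{subsec:pattern} has a nonzero solution.
The degrees of this pattern are polynomial in the size of $\Gamma$, so Proposition \ref{prop:simulation} gives the hypergraph.
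\end{proof}

\begin{theorem}\label{thm:main}
For every $k \geq 3$, generic satisfiability of $k$-uniform hypergraphs is $\PSPACE$-complete under polynomial time many-one reductions.
It remains so for simple hypergraphs of maximum degree at most $2^k+1$.
\end{theorem}

\begin{proof}
The problem lies in $\PSPACE$ by Lemma \ref{lem:generic}.
For hardness, compose the reductions of Proposition \ref{prop:hard}, Theorem \ref{thm:reduction} and Lemma \ref{lem:uniform}.
\end{proof}

\begin{remark}
In algebraic terms, $\RR(H)$ is the value at $(1, \dots, 1)$ of the multigraded Hilbert function of the quotient of $\C[x_q, y_q \mid q \in Q]$ by general multilinear forms, one for each edge.
So it is $\PSPACE$-complete to decide whether this Hilbert function vanishes there, given only the multidegrees of the forms, even when every form is trilinear.
\end{remark}

\subsection{Questions}
Our couplers and parameter gadgets contain edges that share two vertices, whereas a sparse random hypergraph has few short cycles.

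\begin{question}
Does generic satisfiability remain $\PSPACE$-complete for $k$-uniform hypergraphs of girth at least $g$, for every fixed $k \geq 3$ and $g$?
\end{question}

At the other end, a $k$-uniform hypergraph of maximum degree at most $k$ has a system of distinct representatives by Hall's theorem, so it is always generically satisfiable.
Sattath \cite{Sat13} located the degree at which hardness sets in, up to one, when the projectors are part of the input and $k \geq 15$.

\begin{question}
What is the least maximum degree for which generic satisfiability of $k$-uniform hypergraphs is $\PSPACE$-complete?
\end{question}

\end{document}
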